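\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\ep}{\epsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\rsc}{\rho_{\mathrm{sc}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Small gaps of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the smallest gaps between bulk eigenvalues of the random $d$-regular graph and of the Erd\H os--R\'enyi graph $G(n,d/n)$, for $n^{\ep}\le d\le n^{2/3-\ep}$. The rescaled gaps, marked by their locations, have the same Poisson limit as for GOE. We also prove quadratic level repulsion on every polynomial scale. In particular, all bulk eigenvalues of the regular graph are simple outside an event of superpolynomially small probability. The main tool is a local limit theorem for the diagonal blocks that carry nearby eigenvalues.
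\end{abstract}
\maketitle

\section{Introduction}

The eigenvalues of a random graph are expected to behave locally like those of the Gaussian orthogonal ensemble (GOE). For regular graphs this was predicted from numerical experiments \cite{JMRR}. For gaps of typical size it was proved by Huang--Landon--Yau \cite{HLY} for Erd\H os--R\'enyi graphs of degree at least $n^\ep$, and by Bauerschmidt--Huang--Knowles--Yau \cite{BHKY} for regular graphs with
\begin{equation}\label{range}
n^{\ep}\le d\le n^{2/3-\ep}.
\end{equation}
The smallest gap lives on a much finer scale, which these theorems do not reach.

We first define the two models. Fix $\ep>0$ and assume \eqref{range}. In the \emph{regular model}, $nd$ is even, $A$ is the adjacency matrix of a uniformly random simple $d$-regular graph on $n$ vertices, and $\cH\subset\R^n$ is the orthogonal complement of the constant vectors. In the \emph{Erd\H os--R\'enyi model}, $A$ is the adjacency matrix of $G(n,d/n)$ and $\cH=\R^n$. Let $N=\dim\cH$, and let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H=d^{-1/2}A|_{\cH}$. Their empirical distribution tends to the semicircle law $\rsc(x)=\frac1{2\pi}\sqrt{4-x^2}$ on $[-2,2]$.

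Poisson limits for the smallest gaps were first found in determinantal models, by Vinson \cite{V}, Soshnikov \cite{So} and Ben Arous--Bourgade \cite{BB}. Feng--Wei \cite{FW} treated circular ensembles with integer $\beta$. Feng--Tian--Wei \cite{FTW} treated GOE, where the smallest gap has order $n^{-3/2}$. Feng--Li--Yao \cite{FLY} treated GSE and added the locations of the gaps for GOE. They assign to each close pair a diagonal block of a Pfaffian kernel, and use congruence transformations to show that the product of these blocks determines the factorial moments.

Beyond solvable models, Bourgade \cite{Bo} proved universality of the smallest bulk gaps for Wigner matrices with smooth entries. Zhang \cite{Zh} proved it for complex Hermitian Wigner matrices whose entries take sufficiently many values. Tail bounds for gaps were obtained by Nguyen--Tao--Vu \cite{NTV} for discrete matrices, and by Lopatto--Luh \cite{LL} for sparse matrices with independent entries. These bounds are linear in the size of the gap, so they miss the order of the smallest gap. Lopatto and Luh point out the lack of any universality result for the smallest gap of sparse matrices. For regular graphs, whose entries are dependent, we know of no earlier proof even that the bulk eigenvalues are simple.

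The obstacle is that changing one edge moves a bulk eigenvalue by about $n^{-1}d^{-1/2}$, which is far more than $n^{-3/2}$. So one cannot compare with a Gaussian matrix entry by entry. When $d=n^\ep$, about $1/\ep$ orders of perturbation theory exceed the scale $n^{-3/2}$. We work with diagonal blocks of the adjacency matrix itself, loosely analogous to those of the Pfaffian kernel in \cite{FLY}, and we use the higher orders of perturbation theory as a source of smoothness.

\subsection{Main results}
Consider the point process
$$
\Upsilon_n=\sum_{i=1}^{N-1}\delta_{(n^{3/2}(\lambda_{i+1}-\lambda_i),\ \lambda_i)}
$$
restricted to $[0,\infty)\times(-2,2)$, with the vague topology.

\begin{thm}\label{main}
In both models, $\Upsilon_n$ converges in distribution to the Poisson point process with intensity
$$
\frac1{48\pi}\,u\,(4-x^2)^{3/2}\dd u\dd x .
$$
\end{thm}

This is the GOE intensity of \cite{FLY}. Counting the points in $[0,u]\times I$ gives the following.

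\begin{cor}
Let $I\subset(-2,2)$ be a compact interval of positive length, and let $t_k(I)$ be the $k$-th smallest gap $\lambda_{i+1}-\lambda_i$ with $\lambda_i\in I$. Then
$$
\Big(\frac1{96\pi}\int_I(4-x^2)^{3/2}\dd x\Big)^{1/2}n^{3/2}\,t_k(I)
$$
converges in distribution to the law with density $2y^{2k-1}e^{-y^2}/(k-1)!$ on $(0,\infty)$.
\end{cor}

Our second theorem holds on all polynomial scales. Put
$$
M=nH,\qquad \mu_i=n\lambda_i,\qquad g_i=\mu_{i+1}-\mu_i,\qquad \cI_\kappa=[\kappa n,(1-\kappa)n]\cap\mathbb Z .
$$

\begin{thm}\label{rep}
Fix $k\ge1$ and $\kappa,\theta,D>0$. In both models the following holds for large $n$. For distinct $i_1,\dots,i_k\in\cI_\kappa$ and all $t_1,\dots,t_k\ge0$,
\begin{equation}\label{rep1}
\P(g_{i_1}\le t_1,\dots,g_{i_k}\le t_k)\le n^\theta\,t_1^2\cdots t_k^2+n^{-D}.
\end{equation}
For $|x|\le2-\kappa$ and all $t\ge0$,
\begin{equation}\label{rep2}
\P\big(\min_i|\lambda_i-x|\le t/n\big)\le n^\theta t+n^{-D}.
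\end{equation}
\end{thm}

Thus, with probability $1-O(n^{-D})$ for every $D$, the matrix $A$ is invertible and $H$ has no multiple eigenvalue in $[-2+\kappa,2-\kappa]$. We do not treat the spectral edges, or degrees outside \eqref{range}.

Theorem \ref{main} follows from two lemmas. Define $\gamma_i$ by $\int_{-2}^{\gamma_i}\rsc=i/n$. The letter $f_j$ denotes a compactly supported Lipschitz function on $[0,\infty)$, and $\psi,\psi_j$ denote functions in $C_c^\infty(-2,2)$. All of them take values in $[0,1]$. For $0<a\le\ep/10$ put
$$
s=n^{-a},\qquad h=2s,\qquad p_h(y)=\frac{e^{-y^2/(2h^2)}}{2\pi h^2},\qquad S(\psi)=\frac1n\sum_{i<N}\psi(\gamma_i)p_h(g_i).
$$
The first lemma replaces the scale $g_i\asymp n^{-1/2}$ by the much coarser scale $h$.

\begin{lem}\label{lemA}
For fixed $k$ and all sufficiently small $a$,
$$
\E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}\ \prod_{j=1}^kf_j(\sqrt n\,g_{i_j})\psi_j(\gamma_{i_j})
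=\prod_{j=1}^k\Big(2\pi\int_0^\infty f_j(u)u\dd u\Big)\,\E\prod_{j=1}^kS(\psi_j)+o(1).
$$
\end{lem}

\begin{lem}\label{lemB}
For fixed $k$ and all sufficiently small $a$, we have $S(\psi)\to c_\psi:=\frac\pi{12}\int\psi\rsc^3$ in $L^k$.
\end{lem}

Indeed, $\frac{\pi^2}{6}\rsc^3=\frac1{48\pi}(4-x^2)^{3/2}$. Approximate indicators of intervals from above and below. The lemmas then show that the number of points $(\sqrt n g_i,\gamma_i)$ in a finite union of relatively compact rectangles has the required Poisson factorial moments in the limit. Hence this point process converges to the Poisson process. Property (G3) below allows us to replace $\gamma_i$ by $\lambda_i$, which proves Theorem \ref{main}.

We now describe the proof. We apply many random switchings, which preserve the law of the graph. A congruence transformation places each cluster of nearby eigenvalues in its own diagonal block, with no error. To first order these blocks are independent Gaussian matrices. The main task is to show that their joint characteristic function is negligible at all larger polynomial frequencies. At each frequency we select the order of perturbation theory that oscillates there, and isolate it by repeated Cauchy--Schwarz. The resulting multilinear form has high rank, because every neighbouring eigenvalue contributes to it.

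Several ingredients come from earlier work. The switchings are organized as in \cite{BKY,BHY}, and the comparison in Section \ref{compare} follows \cite{BHKY}. Decoupling by Cauchy--Schwarz goes back to Weyl, and was used for random matrices in \cite{CTV}. Choosing the order according to the frequency, and expanding the remainder, follows Berkowitz's local limit theorem for clique counts \cite{Be}. The positivity argument in Lemma \ref{rank} is an analogue of the monotonicity of analytic rank \cite{Lo}. Sections \ref{prelim}--\ref{error} treat the regular model, and Section \ref{ER} treats the other one.

\medskip
\emph{Notation.} We write $X\lesssim Y$ or $X=O(Y)$ with constants that may depend on all fixed parameters. We write $X\prec Y$ if $|X|\lesssim n^\theta Y$ for every $\theta>0$. A quantity is \emph{negligible} if it is $O(n^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We put
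$$
\delta=d^{-1/2},\qquad \omega=n^{-\ep/2},\qquad K=n^\tau,
$$
so that $\max(\delta,d^{3/2}/n)\le\omega\le s^5$. The constant $\tau>0$ is always sufficiently small in terms of $\ep$ and $a$. An exponent $C$ in $K^C$ never depends on $\tau$. For a matrix, $|V|_\infty$ is the largest modulus of an entry, $\|V\|$ is the operator norm and $|V|$ is the Hilbert--Schmidt norm. A GOE matrix $G$ has variance $1$ off the diagonal and $2$ on it.

\section{Preliminaries}\label{prelim}

\subsection{Local laws}
Call a symmetric operator on $\cH$ \emph{$K$-spread} if every interval of length $1$ contains at most $K$ of its eigenvalues, and every unit eigenvector satisfies $n\|u\|_\infty^2\le K$. Its eigenvalues $\xi_\alpha$ then satisfy
\begin{equation}\label{harm}
\sum_{\alpha:\,|\xi_\alpha-z|\ge\eta}|\xi_\alpha-z|^{-1}\lesssim K(\eta^{-1}+\log n),\qquad z\in\mathbb C,\ \eta>0.
\end{equation}
Let $m_H(z)=N^{-1}\Tr(H-z)^{-1}$, and let $m_{\rm sc}$ be the Stieltjes transform of $\rsc$. There is $c=c(\ep)>0$ such that, for all small fixed $\tau,\kappa>0$, the following hold w.o.p.
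\begin{itemize}
\item[(G1)] $\|H\|\le K$.
\item[(G2)] $M$ is $K$-spread.
\item[(G3)] For $i\in\cI_{\kappa/2}$ we have $|\lambda_i-\gamma_i|\le n^{-c}$, and $(\mu_i,\mu_i+K]$ contains at least $\sqrt K$ eigenvalues of $M$.
\item[(G4)] $|(m_H-m_{\rm sc})(x+\ii\eta)|\le K\big((n\eta)^{-1/4}+n^{-\ep/4}\big)$ for $|x|\le2$ and $K/n\le\eta\le10$.
\end{itemize}
Property (G1) follows from \cite[Theorem 1.1]{CGJ}. The others are weak forms of the local semicircle law \cite[Theorem 1.1]{BKY} and of its corollaries on delocalization and eigenvalue counts. We call $A$ \emph{good} if (G1)--(G4) hold.

\subsection{Gaussian estimates}
We use Zaitsev's theorem \cite[Theorem 1.1]{Za}, in the coupling form given by Strassen's theorem.

\begin{thm}\label{zai}
Let $X_1,\dots,X_m$ be independent centered vectors in $\R^q$ with $|X_j|\le L$. For every $y>0$, their sum can be coupled with a centered Gaussian vector $Z$ of the same covariance so that
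$$
\P\Big(\Big|\sum_jX_j-Z\Big|>y\Big)\le Cq^{5/2}\exp\big(-y/(Cq^{5/2}L)\big).
$$
Here $C$ is an absolute constant.
\end{thm}

The next statement is a special case of \cite[Theorem 2.2]{LSY}, combined with the classical convergence of the GOE two-point function at a polynomial rate \cite{DG}. The limiting two-point function $R_2$ is bounded and satisfies $R_2(y)=\pi^2|y|/6+O(y^2)$.

\begin{thm}\label{lsy}
Fix $\zeta\in(0,1/10)$ and $c_0>0$, and let $t\asymp n^{-1+\zeta}$. Let $H_0$ be a deterministic symmetric $N\times N$ matrix with $\|H_0\|\le n$. Suppose that $c_0\le\im m_{H_0}(x'+\ii\eta)\le1/c_0$ for $|x'-x|\le n^{-1/10}$ and $n^{-1+\zeta/2}\le\eta\le10$. Let $\nu_i$ be the eigenvalues of $H_0+\sqrt{t/N}\,G$. Let $\varrho$ be the density at $x$ of the free convolution of the spectral distribution of $H_0$ with the semicircle law of variance $t$. There is $c>0$ such that, for every $O\in C_c^\infty(\R^2)$,
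$$
\Big|\E\sum_{i\ne l}O\big(N\varrho(\nu_i-x),N\varrho(\nu_l-x)\big)-\int O(y,y')R_2(y-y')\dd y\dd y'\Big|\le C_On^{-c},
$$
uniformly in such $H_0$ and $x$.
\end{thm}

By the uniform boundedness principle, for $O$ supported in $[-1,1]^2$ we may take $C_O\lesssim\|O\|_{C^q}$ for some fixed $q$.

\begin{lem}\label{dil}
Let $\Lambda$ be a deterministic symmetric matrix of size at most $K$. Fix $k$. The probability that $k$ prescribed distinct gaps of $\Lambda+G$ are at most $t_1,\dots,t_k>0$, respectively, is bounded by $2\prod_j(K^3t_j)^2$ plus a negligible term.
\end{lem}

\begin{proof}
We may discard the conditions with $t_j>K^{-3}$, and add the condition $|G|\le K^2$, which holds w.o.p. Call the resulting event $\mathcal E$. Write $\Lambda+G=O\diag(\nu)O^T$ with $\nu$ increasing. The density of $(O,\nu)$ with respect to Haar and Lebesgue measure is proportional to
$$
\prod_{i<l}(\nu_l-\nu_i)\,\exp\big(-|O\diag(\nu)O^T-\Lambda|^2/4\big).
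$$
Multiply the $j$-th prescribed gap by $(K^3t_j)^{-1}\ge1$, keeping $O$, $\nu_1$ and the other gaps fixed. This map is injective and has Jacobian $\prod_j(K^3t_j)^{-1}$. The Vandermonde factor increases by at least the same factor. On $\mathcal E$ the matrix moves by at most $kK^{-5/2}$ in Hilbert--Schmidt norm, so the exponential changes by a factor $1+o(1)$. The image of $\mathcal E$ has probability at most $1$, and the bound follows.
\end{proof}

\subsection{Switchings}
Let $\Delta_{vw}=e_ve_w^T+e_we_v^T$. A \emph{random quadruple} $(v_1,v_2,v_3,v_4)$ consists of two independent uniform oriented edges $v_1v_2$ and $v_3v_4$ of $A$. Put
$$
B=\Delta_{v_1v_3}+\Delta_{v_2v_4}-\Delta_{v_1v_2}-\Delta_{v_3v_4}.
$$
This matrix annihilates constant vectors, so it acts on $\cH$. The quadruple is \emph{switchable} if its vertices are distinct and $v_1v_3$, $v_2v_4$ are not edges. This fails with probability $O(d/n)$.

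Given $A$, take $m$ independent random quadruples, with matrices $B_1,\dots,B_m$. Call $j$ \emph{active} if the $j$-th quadruple is switchable and shares no vertex with any other. For $\sigma\in\{0,1\}^m$ set
$$
A^\sigma=A+\sum_{j\ \rm active}\sigma_jB_j .
$$

\begin{lem}\label{inv}
For every $m$ and $\sigma$, the matrix $A^\sigma$ has the law of $A$.
\end{lem}

\begin{proof}
The graph together with its list of quadruples is uniformly distributed on a finite set. For each active $j$ with $\sigma_j=1$, add $B_j$ to the graph and replace the $j$-th quadruple by $(v_1,v_3,v_2,v_4)$. This preserves the set of active indices and replaces $B_j$ by $-B_j$. It is therefore an involution of that finite set.
\end{proof}

\begin{lem}\label{mom}
Fix a good $A$. Let $(u_\alpha)$ be an orthonormal basis of $\cH$ with $n\|u_\alpha\|_\infty^2\le K_1$, where $K_1\ge K$. Put $b=(nu_\alpha^TBu_\beta)_{\alpha,\beta}$. Then $|b|_\infty\le8K_1$, and
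\begin{equation}\label{cov}
n\,\E B|_{\cH}=-4\delta H,\qquad \E\,b_{\alpha\beta}b_{\alpha'\beta'}=8\,\E\,G_{\alpha\beta}G_{\alpha'\beta'}+O(K_1^3\delta).
\end{equation}
\end{lem}

\begin{proof}
The bound on $b$ is immediate. The formula for the mean holds because $\E\Delta_{v_1v_2}=2A/(nd)$, while $\E\Delta_{v_1v_3}$ vanishes on $\cH$.

For vectors $y,y'$ with entries in $[-1,1]$ and averages $\bar y,\bar y'$, (G1) gives
\begin{equation}\label{mix}
\E\,y(v_1)y'(v_2)=y^TAy'/(nd)=\bar y\bar y'+O(K\delta).
\end{equation}
The product $b_{\alpha\beta}b_{\alpha'\beta'}$ is a sum of $64$ terms $K_1^2\prod_{i=1}^4y_i(v_i)$ with such vectors $y_i$. At a cost $O(K_1^3\delta)$ we may therefore take $v_1,\dots,v_4$ independent and uniform. The four terms of $B$ then have vanishing mixed second moments, since each $u_\alpha$ has average zero. Each of them contributes $2\,\E G_{\alpha\beta}G_{\alpha'\beta'}$.
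\end{proof}

From now on $m=\lceil ds^2/4\rceil\le d$, and the $\sigma_j$ are independent fair coins. We write $\E_A$ for the expectation over quadruples and coins. For a good $A$, fix an orthonormal eigenbasis of $M$, and let $b_j$ be the matrix of $nB_j$ in this basis. The switched graph then corresponds to
$$
\diag(\mu_\alpha)+V^\sigma,\qquad V^\sigma=\delta\sum_{j\ \rm active}\sigma_jb_j .
$$

\begin{lem}\label{size}
Fix a good $A$ and a nonempty set $I\subset\{1,\dots,m\}$. W.o.p., at most $K(1+\omega\sqrt{|I|})$ indices of $I$ are inactive, and
$$
\Big|\sum_{j\in I\ \rm active}\sigma_jb_j\Big|_\infty\lesssim K^2\sqrt{|I|}.
$$
In particular $|V^\sigma|_\infty\lesssim K^2s$ w.o.p.
\end{lem}

\begin{proof}
Reveal the quadruples outside $I$, and then those in $I$ one at a time. Call $j\in I$ bad if its quadruple is not switchable or meets an earlier one. Given the past, this has probability $O(d/n)$, and $|I|d/n\le\omega\sqrt{|I|}$. The quadruples in $I$ that are not bad are pairwise disjoint. Such a quadruple is inactive only if it meets a bad one, so there are at most five times as many inactive indices in $I$ as bad ones. Chernoff's bound gives the first claim.

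For the second, apply Hoeffding's inequality to each entry of $\sum_{j\in I}\sigma_jb_j$. Its mean is $O(K\delta|I|)=O(K\sqrt{|I|})$. Then remove the inactive terms.
\end{proof}

\section{Block estimates}

Fix a good $A$ and identify $M$ with $\diag(\mu_\alpha)$. A \emph{cluster} is an interval $\cC$ of indices such that $\{\mu_i\}_{i\in\cC}$ has diameter at most $1$ and lies at distance at least $1/K$ from all other eigenvalues. By (G2), $|\cC|\le K$. Also by (G2), cutting the spectrum at every gap $g_i\ge1/K$ partitions the indices into clusters. We call this the \emph{canonical partition}. Put $\Lambda_\cC=\diag(\mu_i)_{i\in\cC}$.

The next lemma uses the classical description of an invariant subspace as a graph \cite{St}. The point is that it requires only the entries of $V$ to be small.

\begin{lem}\label{block}
For each cluster $\cC$ there is a symmetric $\cC\times\cC$ matrix $Y_\cC(V)$, analytic in the complex symmetric matrix $V$ for $|V|_\infty\le K^{-5}$, such that
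\begin{equation}\label{first}
\|Y_\cC(V)-\Lambda_\cC-V_{\cC\cC}\|\lesssim K^6|V|_\infty^2 .
\end{equation}
For real $V$ it is real, and its eigenvalues are the ordered eigenvalues of $M+V$ with indices in $\cC$.
\end{lem}

\begin{proof}
Use the block index $1$ for $\cC$ and $2$ for its complement, and put $v=|V|_\infty$. We seek $U=\binom{1}{X}$ with $(M+V)U=UZ$. This means that $Z=\Lambda_\cC+V_{11}+V_{12}X$ and
\begin{equation}\label{ric}
X_{\alpha i}=\frac{(V_{21}+V_{22}X-XV_{11}-XV_{12}X)_{\alpha i}}{\mu_i-\mu_\alpha},\qquad i\in\cC,\ \alpha\notin\cC .
\end{equation}
Let $\|X\|_1=\sum|X_{\alpha i}|$. Each numerator is bounded by $v(1+\|X\|_1)^2$, and $\sum_{i,\alpha}|\mu_i-\mu_\alpha|^{-1}\lesssim K^3$ by \eqref{harm}. On the ball $\|X\|_1\le1$, the right side of \eqref{ric} thus has norm and Lipschitz constant $O(K^3v)$. Iteration gives an analytic solution with $\|X\|_1\lesssim K^3v$.

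Define $\Theta=(1+X^TX)^{1/2}$ by its power series, and set
$$
Y_\cC(V)=\Theta^{-1}U^T(M+V)U\Theta^{-1}=\Theta Z\Theta^{-1}.
$$
We have $\|\Theta-1\|\lesssim K^6v^2$ and $\|V_{12}X\|\lesssim K^4v^2$. Also $Z$ is within $O(1)$ of a scalar matrix. This gives \eqref{first}.

For real $V$, the columns of $U\Theta^{-1}$ are an orthonormal basis of an invariant subspace. It remains to identify the indices. Let $E_-$ and $E_+$ lie at distance $1/(2K)$ below and above the cluster. If $(M+tV-E_\pm)y=0$ with $t\in[0,1]$, then \eqref{harm} gives $\|y\|_1\lesssim K^2v\|y\|_1$, so $y=0$. Hence no eigenvalue crosses $E_\pm$, and the eigenvalues of $M+V$ in $(E_-,E_+)$ are those with indices in $\cC$. All $|\cC|$ eigenvalues of $Y_\cC(V)$ lie in this interval by \eqref{first}.
\end{proof}

Applying the lemma to the canonical partition shows that, w.o.p.,
\begin{equation}\label{move}
\max_i|\mu_i(A^\sigma)-\mu_i(A)|\lesssim K^3s=o(1/K).
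\end{equation}

Now take a bounded number of disjoint clusters $\cC_1,\dots,\cC_k$. Let $\mathbb V$ be the Euclidean space of real symmetric block diagonal matrices with these blocks. Define elements of $\mathbb V$ by
$$
\Lambda=\bigoplus_j\Lambda_{\cC_j},\qquad Y=\bigoplus_jY_{\cC_j}(V^\sigma),\qquad Y^G=\Lambda+s\bigoplus_jG_{\cC_j\cC_j}.
$$
On the negligible event $|V^\sigma|_\infty>K^{-5}$ we set $Y=\Lambda$. The blocks of $Y^G$ are independent.

\begin{lem}\label{coup}
Given $A$, one can couple $Y$ and $Y^G$ so that $|Y-Y^G|\le K^Cs^2$ w.o.p., where $C$ is absolute.
\end{lem}

\begin{proof}
By \eqref{first}, Lemma \ref{size} and \eqref{cov}, $Y-\Lambda$ is w.o.p.\ within $K^C(s^2+\omega)$ of the projection onto $\mathbb V$ of
$$
\delta\sum_{j=1}^m\big(\sigma_jb_j-\E_A\sigma_jb_j\big).
$$
The projected summands are independent and bounded by $K^C\delta$, and $\dim\mathbb V\lesssim K^2$. Theorem \ref{zai} couples their sum w.o.p.\ within $K^C\delta$ of a Gaussian vector. Since $4m\delta^2=s^2(1+O(\omega))$, the covariance of this vector differs from that of $Y^G$ by at most $K^Cs^2\omega$ in norm. The covariance of $Y^G$ is $2s^2$ times the identity, so the two centered Gaussian vectors can be coupled w.o.p.\ within $K^Cs\omega$.
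\end{proof}

\section{Main lemmas}

The error in Lemma \ref{coup} is far larger than $n^{-1/2}$. The following estimate, proved in Section \ref{error}, compensates for this. Call a family of disjoint clusters \emph{$p_0$-admissible} if they lie in $\cI_{\kappa/2}$ and have at most $p_0$ elements in total.

\begin{lem}\label{high}
Fix $D\ge1$. There are $C_*\ge3$ and $\tau_0>0$, depending only on $\ep,a,D$, with the following property. Fix $\tau\le\tau_0$ and any $p_0$. Then $\E_Ae^{\ii\Tr\Xi Y}$ is negligible, uniformly over good $A$, $p_0$-admissible families, and $\Xi\in\mathbb V$ with
$$
K^{C_*}/s\le|\Xi|\le n^{3D}.
$$
\end{lem}

It implies a local limit theorem with a relative error.

\begin{lem}\label{llt}
Fix $D\ge1$, then $\tau\le\tau_0(\ep,a,D)$, and then $p_0$. Uniformly over good $A$, $p_0$-admissible families and $n^D$-Lipschitz functions $f:\mathbb V\to[0,1]$,
$$
\E_Af(Y)=\big(1+O(\sqrt s)\big)\,\E f(Y^G)+O(n^{-D}).
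$$
\end{lem}

\begin{proof}
Let $\vartheta$ be a real even Schwartz function on $\mathbb V$ whose Fourier transform equals $1$ for $|\Xi|\le1$ and $0$ for $|\Xi|\ge2$. Put $\vartheta_\eta(y)=\eta^{-\dim\mathbb V}\vartheta(y/\eta)$, and take $\eta_0=n^{-2D}$ and $\eta=sK^{-C_*}$. Then $|f-f*\vartheta_{\eta_0}|\lesssim n^{-D}$.

The Fourier transform of $y\mapsto\E_A(\vartheta_{\eta_0}-\vartheta_\eta)(Y-y)$ is supported in the range of Lemma \ref{high}. So this function is uniformly negligible. It is also negligible in $L^1$, because $|Y-\Lambda|\le1$ and $\vartheta$ decays rapidly. Hence
$$
\E_Af(Y)=\E_A(f*\vartheta_\eta)(Y)+O(n^{-D}).
$$
The same holds for $Y^G$, whose characteristic function has modulus $e^{-s^2|\Xi|^2}$.

Let $\vartheta^*(y)=\sup_{|y'-y|\le1}|\nabla\vartheta(y')|$. For small $\tau$, Lemma \ref{coup} gives $|Y-Y^G|\le\sqrt s\,\eta$ w.o.p. So, up to a negligible term,
$$
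\big|\E_A(f*\vartheta_\eta)(Y)-\E(f*\vartheta_\eta)(Y^G)\big|\le\sqrt s\int\vartheta^*(y)\,\E f(Y^G-\eta y)\dd y .
$$
The region $|y|>K$ contributes a negligible amount. A shift of size at most $K\eta\le sK^{-2}$ changes the density of $Y^G$ by a bounded factor within distance $Ks$ of $\Lambda$, and the mass outside that ball is negligible. The integral is therefore $O(\E f(Y^G))$ plus a negligible term.
\end{proof}

It is important that $\tau_0$ does not depend on $p_0$, since in the next lemma $p_0$ depends on the scale.

\begin{lem}\label{nobig}
For all $\tau_1,D>0$ there is $p_0$ such that, with probability $1-O(n^{-D})$, no $p_0$ consecutive gaps $g_i$ are all smaller than $n^{-\tau_1}$.
\end{lem}

\begin{proof}
We may assume $\tau_1\le\ep/5$. In this proof take $a=\tau_1/2$, so that $s^2=n^{-\tau_1}$. By Lemma \ref{inv} we may consider $A^\sigma$, with $A$ good and fixed. By \eqref{move}, up to a negligible event, $p_0$ given consecutive gaps of $A^\sigma$ can be smaller than $s^2$ only if they lie inside one canonical cluster of $A$. Lemmas \ref{coup} and \ref{dil} bound the probability of this by $2(K^Cs)^{2p_0}$ plus a negligible term, with $C$ absolute. Choose $\tau$ so that $K^C\le s^{-1/2}$, take $p_0>(D+1)/a$, and sum over the position of the gaps.
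\end{proof}

\begin{proof}[Proof of Theorem \ref{rep}]
Since $D$ and $\theta$ are arbitrary, constant factors do not matter, and we may assume $n^{-D}\le t_j\le1$. Choose $a\le\theta/(8k)$. Then choose $\tau$ small enough for Lemma \ref{llt} with $D+1$. By Lemma \ref{nobig}, outside an event of probability $O(n^{-D})$, the graph $A$ is good and its canonical clusters have bounded size. Fix such an $A$ and consider the gaps of $A^\sigma$.

Discard the conditions with $t_j\ge s$. By \eqref{move}, we may assume that each remaining gap lies inside a canonical cluster of $A$. Apply Lemma \ref{llt} to these clusters. As $f$ we take the product of piecewise linear functions of the relevant gaps, equal to $1$ on $[0,t_j]$ and to $0$ beyond $2t_j$. By Lemma \ref{dil}, the conditional probability is
$$
\lesssim\prod_{j=1}^k(K^3t_j/s)^2+n^{-D}.
$$
With $K^3\le1/s$ and Lemma \ref{inv}, this gives \eqref{rep1}.

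For \eqref{rep2} we may assume $n^{-D}\le t\le1/2$, and we decrease $\kappa$ in the definition of a good graph if necessary. Only the $O(K)$ canonical clusters meeting $[nx-1,nx+1]$ matter. The scalar part of a GOE block is a Gaussian variable independent of the traceless part. So each block of $Y^G$ has an eigenvalue within $2t$ of $nx$ with probability $O(t/s)$. Apply Lemma \ref{llt} to each cluster and sum.
\end{proof}

Since $p_h(y)\le h^{-2}$, and $p_h(y)$ is negligible for $y\ge h\log n$, we obtain from \eqref{rep1} that
\begin{equation}\label{pbound}
\E\prod_{j=1}^kp_h(g_{i_j})\prec1\qquad\text{for distinct }i_1,\dots,i_k\in\cI_\kappa .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lemA}]
Choose $\kappa$ so that $\psi_j(\gamma_i)=0$ for $i\notin\cI_{2\kappa}$. By \eqref{rep1}, tuples containing two adjacent indices contribute $\prec1/n$ to the left side. Tuples with equal or adjacent indices contribute $O(h^{-2k}/n)$ to $\E\prod_jS(\psi_j)$. It therefore suffices to show, uniformly over indices in $\cI_{2\kappa}$ at mutual distance at least $2$, that
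\begin{equation}\label{tuple}
\E\prod_jnf_j\big(\sqrt n\,g_{i_j}(A^\sigma)\big)=\prod_j\Big(\int_{\R^2}f_j(|y|)\dd y\Big)\,\E\prod_jp_h\big(g_{i_j}(A)\big)+o(1).
\end{equation}
Take $\tau$ as in Lemma \ref{llt} with $D=k+1$. Let $\mathcal E$ be the event that $A$ is good and that $g_{i_j}(A)\le1$ and $g_{i_j\pm1}(A)\ge1/K$ for all $j$.

The events that $A$ is not good, or that some $g_{i_j}(A)>1$, contribute negligibly to both sides, by \eqref{move}. If $A$ is good and $g_{i_j\pm1}(A)<1/K$, then w.o.p.\ the same gap of $A^\sigma$ is at most $2/K$. Apply \eqref{rep1} with $k+1$ indices, to $A^\sigma$ on the left and to $A$ on the right. It shows that $\mathcal E^c$ contributes $\prec K^{-2}$, hence $o(1)$, to each side.

On $\mathcal E$ the pairs $\{i_j,i_j+1\}$ form an admissible family. The gap of a symmetric $2\times2$ matrix $(y_{il})$ is the length of the vector $(y_{22}-y_{11},2y_{12})$. For the $j$-th block of $Y^G$, this vector is Gaussian with mean $(g_{i_j},0)$ and covariance $h^2$ times the identity. The expectation of the $j$-th factor under $Y^G$ is therefore
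$$
\int_{\R^2}f_j(|y|)\,p_h\big(|n^{-1/2}y-(g_{i_j},0)|\big)\dd y=p_h(g_{i_j})\int_{\R^2}f_j(|y|)\dd y+O(n^{-1/2}h^{-3}).
$$
The blocks are independent. For small $a$, Lemma \ref{llt} and \eqref{pbound} now give \eqref{tuple}.
\end{proof}

\section{Estimates of the leading order term}\label{lead}

Here we prove Lemma \ref{lemB}. In this section the exponents $c,C$ do not depend on $a$.

\subsection{A smooth statistic}
Let $\varphi(y)=c_he^{-y^2/h^2}$, where $c_h\asymp h^{-3/2}$ is chosen so that $\varphi*\varphi=p_h$. For a symmetric operator $X$ on $\cH$ with eigenvalues $\xi_i$, set
\begin{align*}
\widetilde S(X)&=\int\psi(x)\sum_{i<l}\varphi(\xi_i-nx)\varphi(\xi_l-nx)\dd x\\
&=\frac12\int\psi(x)\Big[\big(\Tr\varphi(X-nx)\big)^2-\Tr\varphi^2(X-nx)\Big]\dd x .
\end{align*}
The pair $i<l$ contributes $n^{-1}p_h(\xi_l-\xi_i)\big(\psi(\frac{\xi_i+\xi_l}{2n})+O(1/n)\big)$. For $X=M$, a pair with $l\ge i+2$ matters only if $g_i,g_{i+1}\le h\log n$. So (G2), (G3) and \eqref{rep1} give
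$$
\E|\widetilde S(M)-S(\psi)|\prec h^2+n^{-c}h^{-2}.
$$
Put $\Phi=(\widetilde S-c_\psi)^2$. We shall prove that, for small $a$,
\begin{equation}\label{goal}
\E\Phi(M)\lesssim h^2 .
\end{equation}
Then $\E|S(\psi)-c_\psi|\lesssim h$. Also $\E S(\psi)^{2k}\prec1$ for small $a$, by \eqref{pbound}. The inequality $\E|Z|^k\le(\E|Z|)^{1/2}(\E|Z|^{2k-1})^{1/2}$ then gives Lemma \ref{lemB}.

\subsection{Adding a Gaussian component}\label{compare}
Let $\zeta>0$ be small in terms of $\ep$, and assume $a\le\zeta$ and $\tau\le\zeta/20$. With an independent GOE matrix $G$ on $\cH$, set
$$
M_t=e^{-t/2}M+\sqrt{n(1-e^{-t})}\,G,\qquad 0\le t\le t_*:=n^{-1+\zeta}.
$$

\begin{lem}\label{spread}
For good $A$ and each $t\le t_*$, the operator $M_t$ is w.o.p.\ $K_1$-spread, where $K_1=n^{3\zeta}$.
\end{lem}

\begin{proof}
Let $z=E+\ii\eta$ with $\eta=n^{2\zeta}$, and let $\Omega=|e^{-t/2}M-z|^{-1/2}$, where the absolute value is taken in the sense of functional calculus. Then $\|\Omega\|^2\le1/\eta$ and $\Tr\Omega^2\lesssim K\log n$. Chevet's inequality and Gaussian concentration give, w.o.p.,
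$$
\sqrt{nt}\,\|\Omega G\Omega\|\le Kn^{\zeta/2}\|\Omega\|(\Tr\Omega^2)^{1/2}\le1/2 .
$$
Since $\Omega(e^{-t/2}M-z)\Omega$ is unitary, it follows that $|y^T(M_t-z)^{-1}y|\le2\|\Omega y\|^2$ for real $y$. If $y$ is the projection of $e_v$ onto $\cH$, then $\|\Omega y\|^2\lesssim K^2n^{-1}\log n$ by (G2). Take imaginary parts. We obtain $\sum u(v)^2\le K_1/n$, where the sum is over orthonormal eigenvectors of $M_t$ with eigenvalues within $\eta$ of $E$. This bounds the eigenvectors, and summing over $v$ bounds their number. A union bound over integers $|E|\le n^2$ finishes the proof.
\end{proof}

Let $\Gamma$ denote quantities of the form $n^{C\zeta}$ with $C$ absolute. Suppose $X$ is $K_1$-spread, and write $V$ in an eigenbasis of $X$. We claim that $\Phi(X+V)$ is a power series in the entries of $V$, and that the moduli of its coefficients of degree $q$ have sum at most $\Gamma^{q+1}$.

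To see this, express the two traces in $\widetilde S$ by Cauchy's formula on the lines $\im z=\pm h$, and expand $\Tr(z-X-V)^{-1}$ in a Neumann series. The coefficients of degree $q$ have absolute sum at most $(\sum_\alpha|z-\xi_\alpha|^{-1})^{q+1}\le\Gamma^{q+1}$, by \eqref{harm}. Bounds of this form survive the integrations and products that define $\Phi$. For arbitrary $X$, the same argument bounds the derivatives of $\Phi$ by powers of $n$. So events of negligible probability can be ignored below.

Take one random quadruple, and let $\chi$ be the indicator that it is switchable. By Lemma \ref{inv},
$$
\E\big[\Phi(M_t+e^{-t/2}\delta\chi\,nB)-\Phi(M_t)\big]=0 .
$$
Expand to second order in an eigenbasis of $M_t$. The remainder is $O(\Gamma\delta^3)$, and removing $\chi$ costs $O(\Gamma\delta d/n)$. Both are $O(\Gamma\delta^2\omega)$. Lemma \ref{mom} and the bound on the coefficients then give
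\begin{equation}\label{stein}
\E\Big[-\frac{4\delta^2}{n}e^{-t/2}\,\partial\Phi(M_t)[M]+4\delta^2e^{-t}\,\partial^2\Phi(M_t)[\widetilde G,\widetilde G]\Big]=O(\Gamma\delta^2\omega),
\end{equation}
where $\widetilde G$ is an independent GOE matrix. By Gaussian integration by parts, the left side equals $\frac{8\delta^2}{n}\frac{\rm d}{{\rm d}t}\E\Phi(M_t)$. We fix $\zeta$ so small that
\begin{equation}\label{comp}
|\E\Phi(M)-\E\Phi(M_{t_*})|\lesssim n^\zeta\Gamma\omega\le n^{-\ep/4}.
\end{equation}

\subsection{Proof of \eqref{goal}}
Condition on a good $A$. If $X$ is $K_1$-spread, then $|\partial\widetilde S/\partial\xi_i|\lesssim K_1h^{-3}/n$. The squared Hilbert--Schmidt norm of the gradient of $\widetilde S$ is the sum of the squares of these derivatives. The Gaussian Poincar\'e inequality therefore gives
\begin{equation}\label{var}
\operatorname{Var}\big(\widetilde S(M_{t_*})\mid A\big)\lesssim nt_*\cdot n\,(K_1h^{-3}/n)^2\lesssim n^{13\zeta-1}.
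\end{equation}

For the conditional mean, apply Theorem \ref{lsy} at each $x\in\operatorname{supp}\psi$, with $H_0=e^{-t_*/2}H$ and $t=(1-e^{-t_*})N/n$. Its hypothesis follows from (G4). The Stieltjes transform of the free convolution is the unique solution in the upper half-plane of $w=m_{H_0}(z+tw)$. By (G4) and Rouch\'e's theorem near $m_{\rm sc}(x)$, we get $\varrho=\rsc(x)+O(n^{-c})$. The rescaled test function $\varphi\otimes\varphi$ can be cut off to $[-1,1]^2$ with negligible error, and its $C^q$ norm is $O(h^{-q-3})$. Writing $\varrho'=N\varrho/n$, we obtain
\begin{align*}
\E\big[\widetilde S(M_{t_*})\mid A\big]&=\int\psi(x)\,\varrho'^2\int_0^\infty p_h(y)R_2(\varrho'y)\dd y\dd x+O(n^{-c}h^{-C})\\
&=c_\psi+O(h+n^{-c}h^{-C}).
\end{align*}
Here we used $\int_0^\infty yp_h(y)\dd y=1/(2\pi)$. Together with \eqref{comp} and \eqref{var}, this proves \eqref{goal} for small $a$.

\section{Estimates of the error terms}\label{error}

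It remains to bound the high frequencies, that is, to prove Lemma \ref{high}. Fix $A$, the clusters and $\Xi$. Put $r_0=\lceil3D/a\rceil$ and $C_*=r_0+2$. In this section an exponent $C$ in $K^C$ depends only on $r_0$. We take $\tau$ so small that each such power is at most $s^{-1/2}$.

\subsection{Taylor coefficients}
Let
$$
F(V)=\Tr\Xi\Big(\bigoplus_jY_{\cC_j}(V)-\Lambda\Big),
$$
and let $F_q=\partial^qF(0)$, a symmetric $q$-linear form. For linear and multilinear forms, $\|\cdot\|$ denotes the norm with respect to $|\cdot|_\infty$. By Lemma \ref{block}, $|F|\lesssim|\Xi|$ for $|V|_\infty\le K^{-5}$. Cauchy's estimates give
\begin{equation}\label{cauchy}
\|F_q\|\lesssim|\Xi|K^{5q}\qquad\text{for each fixed }q.
\end{equation}
We also need a lower bound. Below, $e_\nu$ is a coordinate vector in the eigenbasis.

\begin{lem}\label{diag}
Let $2\le r\le r_0$. There are a set $\cN$ of at least $\sqrt K/2$ indices outside the clusters, and real unit vectors $w_\nu$, $\nu\in\cN$, supported on one cluster, with the following property. Put $P_\nu=w_\nu e_\nu^T+e_\nu w_\nu^T$ and $Q_\nu=e_\nu e_\nu^T$. Then
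$$
F_r(P_{\nu_1},P_{\nu_2},Q_{\nu_3},\dots,Q_{\nu_r})
$$
vanishes unless $\nu_1=\dots=\nu_r$, and in that case its modulus is at least $|\Xi|K^{-r}$.
\end{lem}

\begin{proof}
Let $\cC$ be a cluster whose block contains an entry of $\Xi$ of maximal modulus. This modulus is at least $|\Xi|/p_0$. By (G3) we can choose $\cN$ outside all the clusters so that $0<\mu_\nu-\mu_i\le2K$ for $\nu\in\cN$ and $i\in\cC$.

Take $w_\nu$ supported on $\cC$, and let $V=\sum_\nu(x_\nu P_\nu+y_\nu Q_\nu)$. The blocks of the other clusters do not depend on $x,y$. For $\cC$, equation \eqref{ric} gives, as $x\to0$,
$$
X_{\nu i}=\frac{x_\nu w_\nu(i)}{\mu_i-\mu_\nu-y_\nu}+O(|x|^3),
$$
and the other rows of $X$ vanish. Moreover $Y_\cC=\Lambda_\cC+V_{12}X+\frac12[X^TX,\Lambda_\cC]+O(|x|^4)$. The commutator is antisymmetric and $\Xi$ is symmetric, so
$$
F(V)=\frac12\sum_{\nu}x_\nu^2\sum_{i,l\in\cC}\Xi_{il}w_\nu(i)w_\nu(l)\Big(\frac1{\mu_i-\mu_\nu-y_\nu}+\frac1{\mu_l-\mu_\nu-y_\nu}\Big)+O(|x|^4).
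$$
This proves the vanishing. The diagonal value is $(r-2)!\,w_\nu^T\Xi^{(\nu)}w_\nu$, where
$$
\Xi^{(\nu)}_{il}=\Xi_{il}\big((\mu_i-\mu_\nu)^{1-r}+(\mu_l-\mu_\nu)^{1-r}\big).
$$
The two terms in the bracket have the same sign. Hence $\|\Xi^{(\nu)}\|\ge(2K)^{1-r}|\Xi|/p_0\ge|\Xi|K^{-r}$ for large $n$. Take for $w_\nu$ an eigenvector that attains this norm.
\end{proof}

\subsection{The order adapted to the frequency}
Let $L=|\Xi|K^{-r_0-1}\ge K/s$, and let $r$ be the largest integer with $(K/s)^r\le L$. Then $1\le r\le r_0$ and $(s/K)^2\le L^{-1/r}\le s/K$. Put
$$
m'=\lceil dL^{-2/r}\rceil,\qquad s'=\delta\sqrt{m'},\qquad T=(s')^rF_r .
$$
We have $m'\ge n^{\ep/2}$, $rm'\le m$, and
\begin{equation}\label{scale}
K^{r_0+1}\le|\Xi|(s')^r\le2K^{r_0+1},\qquad \|T\|\le K^C .
\end{equation}
Choose disjoint sets $I_1,\dots,I_r\subset\{1,\dots,m\}$ of size $m'$, and let $\sigma'$ be an independent copy of $\sigma$. For $l<r$, and for active $j\in I_r$, define
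$$
W_l=\frac1{\sqrt{m'}}\sum_{i\in I_l\ \rm active}(\sigma_i-\sigma_i')b_i,\qquad c_j=\frac1{\sqrt{m'}}\,T(W_1,\dots,W_{r-1},b_j).
$$
Put $c_j=0$ for inactive $j\in I_r$.

\begin{lem}\label{rank}
W.o.p., $\max_j|c_j|\le1$ and $\sum_jc_j^2\ge K^2$.
\end{lem}

\begin{proof}
Define $\widehat W_l$ like $W_l$, but with the sum over all of $I_l$. These matrices are independent of each other and of $(b_j)_{j\in I_r}$. By Lemma \ref{size}, w.o.p.,
\begin{equation}\label{What}
|W_l|_\infty+|\widehat W_l|_\infty\lesssim K^2,\qquad |W_l-\widehat W_l|_\infty\lesssim K^2n^{-\ep/4}.
\end{equation}
This gives $|c_j|\le K^C/\sqrt{m'}\le1$.

For a real linear form $\ell$ put $\|\ell\|_G^2=\E\,\ell(G)^2$. The norm $\|\ell\|$ is the sum of the moduli of the coefficients of $\ell$. So \eqref{cov} gives
\begin{equation}\label{ell}
\E_A\ell(b_1)^2=8\|\ell\|_G^2+o(1)\qquad\text{if }\|\ell\|\le K^C .
\end{equation}
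Let $\hat\ell=T(\widehat W_1,\dots,\widehat W_{r-1},\cdot\,)$. By \eqref{What}, Lemma \ref{size}, Hoeffding's inequality and \eqref{ell}, w.o.p.,
$$
\sum_jc_j^2=\frac1{m'}\sum_{j\in I_r}\hat\ell(b_j)^2+o(1)=8\|\hat\ell\|_G^2+o(1).
$$
It thus suffices to show that $\|\hat\ell\|_G\ge K$ w.o.p. For $r=1$ this follows from \eqref{scale}, since $\|F_1\|_G^2=2|\Xi|^2$ by \eqref{first}.

Let $r\ge2$. With an independent GOE matrix $G$, Markov's inequality gives
\begin{equation}\label{markov}
\P_A(\|\hat\ell\|_G<K)\le2\,\E_Ae^{-\|\hat\ell\|_G^2/(2K^2)}=2\,\E_A\exp\big(\ii K^{-1}T(\widehat W_1,\dots,\widehat W_{r-1},G)\big).
\end{equation}
Take independent standard Gaussian variables $Z_{l,\nu}$. Put $G_l=\sum_{\nu\in\cN}Z_{l,\nu}P_\nu$ for $l=1,2$, and $G_l=\sum_{\nu\in\cN}Z_{l,\nu}Q_\nu$ for $l\ge3$. Each of the families $(P_\nu)$ and $(Q_\nu)$ is orthogonal, with squared norms at most $2$. Therefore $\E\ell(G_l)^2\le\|\ell\|_G^2$, that is,
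$$
\E e^{\ii\ell(G)}\le\E e^{\ii\ell(G_l)} .
$$
If $\|\ell\|\le K^C$, then \eqref{ell} and the bound $\cos^2y\le1-y^2/2$ for small $y$ also give
\begin{equation}\label{posit}
0\le\E_Ae^{\ii\ell(\widehat W_l)}=\Big(\E_A\cos^2\frac{\ell(b_1)}{2\sqrt{m'}}\Big)^{m'}\le e^{-\E_A\ell(b_1)^2/8}\le2e^{-\|\ell\|_G^2/2}\le2\,\E e^{\ii\ell(G_l)} .
\end{equation}
Now replace the arguments of $T$ in \eqref{markov} by $G_1,\dots,G_r$, one at a time. Given the other arguments, the phase is a linear form, whose norm is at most $K^C$ w.o.p. All the conditional expectations involved are nonnegative. So each replacement costs at most a factor $2$ and a negligible term.

By Lemma \ref{diag} and \eqref{scale}, $K^{-1}T(G_1,\dots,G_r)=\sum_\nu t_\nu Z_{1,\nu}\cdots Z_{r,\nu}$ with $|t_\nu|\ge1$. The final expectation is therefore
$$
\prod_{\nu\in\cN}\E\exp\big(-t_\nu^2Z_{2,\nu}^2\cdots Z_{r,\nu}^2/2\big)\le e^{-c\sqrt K},
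$$
with $c=c(r)>0$. This is negligible.
\end{proof}

\subsection{Proof of Lemma \ref{high}}
Fix a large integer $J>r_0$, and let $\widetilde F$ be the Taylor polynomial of $F$ of degree $J$. By Lemma \ref{size} and Cauchy's estimates,
\begin{equation}\label{trunc}
|\E_Ae^{\ii\Tr\Xi Y}|\le|\E_Ae^{\ii\widetilde F(V^\sigma)}|+O(n^{3D}s^{J/2}).
\end{equation}
For a function of the coins, let $\nabla_l$ denote the function minus its value after $(\sigma_i)_{i\in I_l}$ is replaced by $(\sigma'_i)_{i\in I_l}$. The coins are independent of each other and of the quadruples. So $r-1$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{weyl}
|\E_Ae^{\ii\widetilde F(V^\sigma)}|^{2^{r-1}}\le\E_A\big|\E_r\exp\big(\ii\nabla_1\cdots\nabla_{r-1}\widetilde F(V^\sigma)\big)\big|,
\end{equation}
where $\E_r$ averages over $(\sigma_j)_{j\in I_r}$ only.

Let $V_r=\delta\sum_{j\in I_r\ \rm active}\sigma_jb_j$. Subtract from the phase in \eqref{weyl} its value when all coins in $I_r$ are $0$. This does not change the modulus of the inner expectation. What remains is an $r$-fold difference of $\widetilde F$. It equals the average of
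$$
\partial^r\widetilde F(U)[s'W_1,\dots,s'W_{r-1},V_r]
$$
over $U$ in a parallelepiped. By Lemma \ref{size}, w.o.p., $|U|_\infty\lesssim K^2s$ on this parallelepiped and $|V_r|_\infty\lesssim K^2s'$. By \eqref{cauchy}, we then have $\|\partial^r\widetilde F(U)-F_r\|\lesssim|\Xi|K^{5r+7}s$. In view of \eqref{scale}, the remaining phase is
$$
\sum_{j\in I_r}c_j\sigma_j+\mathcal R,\qquad |\mathcal R|\le K^Cs\le\sqrt s\quad\text{w.o.p.}
$$
Here the $c_j$ do not depend on the coins in $I_r$. The remainder $\mathcal R$ is a polynomial of degree at most $J$ in these coins, and its coefficients are always bounded by a fixed power of $n$. In particular $\E_A|\mathcal R|^J\lesssim s^{J/2}$.

Replace $e^{\ii\mathcal R}$ by $\sum_{q<J}(\ii\mathcal R)^q/q!$, at a cost $O(s^{J/2})$. This sum is a polynomial in the coins of $I_r$ of degree at most $J^2$. The moduli of its coefficients have sum at most $n^{C_J}$ for some constant $C_J$. For each monomial $\mathfrak m$, on the event of Lemma \ref{rank},
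$$
\Big|\E_r\,\mathfrak m\,e^{\ii\sum_jc_j\sigma_j}\Big|\le\prod_{j:\ \sigma_j\text{ not in }\mathfrak m}|\cos(c_j/2)|\le e^{-(K^2-J^2)/8}.
$$
This is negligible, so the right side of \eqref{weyl} is $O(s^{J/2})$. The integer $J$ is arbitrary, and the restriction on $\tau$ does not depend on it. Together with \eqref{trunc}, this proves Lemma \ref{high}. The proofs of Theorems \ref{main} and \ref{rep} for the regular model are complete.

\section{The case of Erd\H os--R\'enyi graphs}\label{ER}

The model entered the proof only through (G1)--(G4), Lemmas \ref{inv}--\ref{size} and the identity \eqref{stein}. We now supply these for $G(n,d/n)$.

\subsection{Local laws and edge moves}
Let $\mathbf e=n^{-1/2}(1,\dots,1)^T$ and $H^\circ=H-\sqrt d\,\mathbf e\mathbf e^T$, and let $\bar d$ be the average degree. Replace (G1) by the following conditions: $\|H^\circ\|\le K$, all degrees are at most $2d$, and $|\bar d/d-1|\le K\delta n^{-1/2}$. The conditions on the degrees hold w.o.p.\ by Chernoff's bound. The norm bound and (G2)--(G4) hold w.o.p.\ by the norm estimate, local law and delocalization theorem for sparse matrices \cite{EKYY,HKM}.

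A random quadruple now consists of a uniform oriented edge $v_1v_2$ and two independent uniform vertices $v_3,v_4$. We put $B=\Delta_{v_3v_4}-\Delta_{v_1v_2}$. The quadruple is switchable if its vertices are distinct and $v_3v_4$ is not an edge. The involution in Lemma \ref{inv} replaces it by $(v_3,v_4,v_1,v_2)$, and the empty graph is left fixed. The probability of a graph with its quadruples depends only on the number of edges, which the involution preserves. So Lemma \ref{inv} holds.

For good $A$, in operator norm,
$$
n\,\E B=2\mathbf e\mathbf e^T-2A/\bar d=-2\delta H^\circ+O(K\delta n^{-1/2}).
$$
Each $v_i$ takes any given value with probability $O(1/n)$, and a quadruple fails to be switchable with probability $O(d/n)$. Hence the proof of Lemma \ref{size} is unchanged.

\subsection{Estimates of the moments}
We use Lemma \ref{mom} only in eigenbases of $M_t$, including $t=0$. W.o.p., $M_t/n$ is the sum of $e^{-t/2}\sqrt d\,\mathbf e\mathbf e^T$ and a matrix of norm at most $2K$. Its top eigenvalue therefore exceeds $\sqrt d/2$, and the others are $O(K)$. Put $\varepsilon_\alpha=u_\alpha^T\mathbf e$. Projecting the eigenvalue equation onto $\mathbf e$ and onto $\mathbf e^\perp$ gives
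\begin{equation}\label{over}
|\varepsilon_\alpha|\lesssim K\delta\quad(\alpha<N),\qquad \varepsilon_N^2=1-O(K^2\delta^2).
\end{equation}
The estimate \eqref{mix} still holds, with $\bar d$ in the denominator. Passing to four independent vertices as before, we find
\begin{align*}
\E\,b_{\alpha\beta}b_{\alpha'\beta'}&=4\,\E\,G_{\alpha\beta}G_{\alpha'\beta'}-8\varepsilon_\alpha\varepsilon_\beta\varepsilon_{\alpha'}\varepsilon_{\beta'}+O(K_1^3\delta)\\
&=4\,\E\,G^\circ_{\alpha\beta}G^\circ_{\alpha'\beta'}+O(K_1^3\delta).
\end{align*}
Here $G^\circ$ is $G$ with its $(N,N)$ entry set to zero.

Take $m=\lceil ds^2/2\rceil$. The index $N$ forms a canonical cluster by itself, and this cluster is never used in Lemma \ref{coup}. For all other clusters that lemma holds as stated. In Section \ref{error} replace $G$ by $G^\circ$. The matrices $\Xi$, $P_\nu$ and $Q_\nu$ do not involve the index $N$. The constant $8$ in \eqref{ell} becomes $4$, which is enough for \eqref{posit} and for Lemma \ref{rank}.

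Finally, the expansion in Section \ref{compare}, multiplied by $2$, gives \eqref{stein} with $nH^\circ$ in place of $M$ and $\widetilde G^\circ$ in place of $\widetilde G$. The function $\Phi$ depends only on the eigenvalues $\xi_\alpha$. Its derivatives in $\xi_N\ge n\sqrt d/2$ are negligible, so we may restore $\widetilde G$. By \eqref{over},
$$
\partial\Phi(M_t)[M-nH^\circ]=n\sqrt d\sum_\alpha\frac{\partial\Phi}{\partial\xi_\alpha}\,\varepsilon_\alpha^2=O(n\Gamma\delta).
$$
So restoring $M$ costs $O(\Gamma\delta^3)$, and \eqref{stein} holds. The remaining arguments apply without change. This proves Theorems \ref{main} and \ref{rep} for the Erd\H os--R\'enyi model.

\end{document}
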